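\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\renewcommand{\H}{\mathbb{H}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\e}{\varepsilon}
\newcommand{\osc}{\operatorname{osc}}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}{Definition}
\newtheorem{rema}{Remark}

\begin{document}

\title[Coarea formulas on submanifolds with stratified tangents]{Ahlfors regularity and coarea formulas on submanifolds of Carnot groups with stratified tangents}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that an intrinsic $C^1$ submanifold of a Carnot group is locally Ahlfors regular and carries the coarea formula as soon as its tangent groups are stratified. Neither a complementary subgroup nor a modulus of continuity is required. For submersions with stratified kernel, the reverse coarea inequality then holds with constant one on every single level. In Heisenberg groups we determine exactly which differentials force the level sets to be lower Ahlfors regular.
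\end{abstract}

\maketitle

\section{Introduction}
The coarea formula recovers an integral over the domain of a map from the measures of its level sets. In Carnot groups the main difficulty lies in the level sets themselves. Let $\G$, $\M$ be Carnot groups of metric dimension $Q$, $P$, and let $f$ be a continuously Pansu differentiable map between them. Magnani \cite{Mag02} proved that the integral of the spherical measures of the level sets is at most the integral of the coarea factor $C_P(Df)$. Equality holds for sufficiently smooth contact maps \cite{KV}. Julia, Nicolussi Golo and Vittone \cite{JNV} proved it when $\ker Df$ has a complementary subgroup wherever $Df$ is surjective. The regular level sets are then intrinsic graphs, and \cite{JNV} also contains a coarea formula on such graphs, under a further splitting assumption. Without a splitting, Kozhevnikov \cite{Koz} found submersions $\H^1\to\R^2$ with level sets of zero or infinite measure. For maps $\H^n\to\R^{2n}$ the formula was obtained under a H\"older condition on $Df$ in \cite{Koz,MST}, and for all Lipschitz maps by Antonelli and Young \cite{AY}, who leave open the targets $\R^p$ with $n<p<2n$. For arbitrary groups, Corni \cite{Corni} proved the reverse inequality
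\begin{equation}\label{corni}
\int_A C_P(Df)\,d\cS^Q\le C\int_\M \cS^{Q-P}(A\cap f^{-1}(m))\,d\cS^P(m),
\end{equation}
assuming that $Df$ is everywhere surjective and that almost all level sets are lower Ahlfors regular, with uniform constants.

We show that both the Ahlfors regularity and the coarea formula follow from an algebraic property that does not involve splittings. Call a non-trivial homogeneous subgroup \emph{stratified} if it is generated by its first layer. By a \emph{regular submanifold} we mean a relatively closed set whose blow-ups converge uniformly to homogeneous subgroups (Definition \ref{regular}). Every level set of a submersion is of this kind.

\begin{theo}\label{main}
Let $\Omega\subset\G$ be open and let $\Sigma\subset\Omega$ be a regular submanifold whose tangent groups $\T_x$ are stratified, of metric dimension $N$.
\begin{itemize}
\item[(i)] If $x_j\to x$ in $\Sigma$ and $r_j\to0$, then $\cS^N\llcorner\delta_{1/r_j}(x_j^{-1}\Sigma)$ converges weakly to $\cS^N\llcorner\T_x$. In particular, for $x$ in a compact subset of $\Sigma$ and all small $r$,
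$$2^{-N-1}r^N\le\cS^N(\Sigma\cap B(x,r))\le 2r^N.$$
\item[(ii)] If $P\le N$, then for every $f\in C^1_\G(\Omega,\M)$ and every Borel set $A\subset\Sigma$
$$\int_A C_P(Df(x)|_{\T_x})\,d\cS^N(x)=\int_\M\cS^{N-P}(A\cap f^{-1}(m))\,d\cS^P(m).$$
\end{itemize}
\end{theo}

The case $\Sigma=\Omega$ turns \eqref{corni} into an equality with $C=1$ and removes both of its hypotheses. Our main concern is with the other choices of $\Sigma$. They give information on null sets of levels, which are invisible to \eqref{corni} and to the coarea formula on $\G$. For instance, for submersions $\H^n\to\R^{2n}$ the formula holds over individual two-dimensional planes of the target (Corollary \ref{planes}). When the kernel itself is stratified, one can localize to a single level.

\begin{theo}\label{every}
Let $f\in C^1_\G(\Omega,\M)$, and assume that $Df(x)$ is surjective with stratified kernel at every $x\in\Omega$. Then all the level sets of $f$ are Ahlfors $(Q-P)$-regular, uniformly on compact subsets of $\Omega$. For \emph{every} $m\in\M$ and every $\psi\in C_c(\Omega)$,
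\begin{equation}\label{level}
\lim_{\rho\to0}\frac1{\cS^P(B(m,\rho))}\int_{f^{-1}(B(m,\rho))}\psi\,C_P(Df)\,d\cS^Q=\int_{f^{-1}(m)}\psi\,d\cS^{Q-P}.
\end{equation}
In particular, for every $m\in\M$ and every compact set $A\subset\Omega$,
\begin{equation}\label{reverse}
\limsup_{\rho\to0}\frac1{\cS^P(B(m,\rho))}\int_{A\cap f^{-1}(B(m,\rho))}C_P(Df)\,d\cS^Q\le\cS^{Q-P}(A\cap f^{-1}(m)).
\end{equation}
\end{theo}

If $n<p\le 2n-2$, no surjective h-homomorphism $\H^n\to\R^p$ has a complemented kernel, whereas a generic one has a stratified kernel. In Heisenberg groups, splitting and stratification turn out to be the only two reasons for which the hypothesis of \cite{Corni} can be automatic.

\begin{theo}\label{heis}
Let $L:\H^n\to\R^p$ be a surjective h-homomorphism, and consider the continuously Pansu differentiable maps $f:\H^n\to\R^p$ with $f(0)=0$ and $Df(0)=L$.
\begin{itemize}
\item[(i)] If $p\le n$, or if $\ker L$ is not abelian, then the level sets of every such $f$ are uniformly lower Ahlfors regular near $0$.
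\item[(ii)] Otherwise, for some such $f$ this fails in every neighbourhood of $0$, even after discarding a null set of levels. Moreover, for $m=0$ and every small ball $A$ centered at $0$, the left side of \eqref{reverse} is infinite and the right side is zero.
\end{itemize}
\end{theo}

In step two, our assumption is the weakest possible one on the isomorphism class of the tangent group (Remark \ref{steptwo}).

The core of the paper is Theorem \ref{core}, a Carleson estimate for the flatness of a set that is close to the cosets of a stratified subgroup at all scales. Such a set has no given measure and need not be a graph, so the measure and the estimate are obtained together, by induction on the scale. That square sums of $\beta$-numbers govern the measure of a non-split level set is the idea of \cite{AY}, where it is combined with Dorronsoro's theorem in the ambient group \cite{Dor,FO}. For intrinsic Lipschitz hypersurfaces of $\H^n$, $n\ge2$, a Carleson estimate was proved in \cite{CLY}. Our approximating surfaces follow Reifenberg's scheme (see \cite{DT}). We count weights of left invariant forms in the spirit of \cite{KMX}, and Claim 4 below uses a version of Wilson's square function \cite{Wil}. The counterexample is a variant of those in \cite{Koz}.

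\section{Preliminary definitions and results}
We identify a Carnot group with its Lie algebra $\G=V_1\oplus\dots\oplus V_\iota$. It carries dilations $\delta_t$, a homogeneous distance $d$ with closed balls $B(x,r)$, and a Euclidean norm $|\cdot|$ for which the layers are orthogonal. We write $a\lesssim b$ or $a=O(b)$ for an inequality up to a constant. On bounded sets $|x|\lesssim d(0,x)\lesssim|x|^{1/\iota}$. The measure $\cS^\alpha$ is built by giving a ball of radius $r$ the size $r^\alpha$. An \emph{h-homomorphism} is a homomorphism commuting with dilations, and $C^1_\G(\Omega,\M)$ is the class of maps with continuous Pansu differential. A \emph{submersion} is a map of this class with everywhere surjective differential.

Set $\Delta_{x,r}(y)=\delta_{1/r}(x^{-1}y)$. The words ``in the chart $(x,r)$'' mean ``after applying $\Delta_{x,r}$''. For a measure $\mu$ on a set of metric dimension $\alpha$ we put $\mu_{x,r}=r^{-\alpha}(\Delta_{x,r})_\#\mu$.

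If $\K\subset\G$ is a homogeneous subgroup of metric dimension $N\ge P$, the \emph{coarea factor} of an h-homomorphism $L:\K\to\M$ is the constant such that
$$\int_\M\cS^{N-P}(A\cap L^{-1}(m))\,d\cS^P(m)=C_P(L)\,\cS^N(A)\qquad\text{for all Borel }A\subset\K.$$
It exists by uniqueness of the Haar measure, and it is positive exactly when $L$ is surjective.

\begin{defi}\label{regular}
A set $\Sigma$ is \emph{$\e$-flat with respect to $\K$} in an open set $U$ if $\Sigma\cap U$ is closed in $U$ and the following holds whenever $x\in\Sigma$ and $B(x,2r)\subset U$: the set $\Sigma\cap B(x,r)$ lies within distance $\e r$ of $x\K$, and $x\K\cap B(x,r)$ lies within distance $\e r$ of $\Sigma$.

A relatively closed set $\Sigma\subset\Omega$ is a \emph{regular submanifold} if for each $x\in\Sigma$ there is a homogeneous subgroup $\T_x$ such that, for every $\e>0$, $\Sigma$ is $\e$-flat with respect to $\T_x$ in some neighbourhood of $x$.
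\end{defi}

Equivalently, $\Delta_{x_j,r_j}\Sigma\to\T_x$ in the local Hausdorff sense whenever $x_j\to x$ in $\Sigma$ and $r_j\to0$. In particular $\T_x$ depends continuously on $x$. The flatness of level sets is known from \cite{Koz}; we recall the argument.

\begin{prop}\label{levelflat}
Let $f\in C^1_\G(\Omega,\M)$ be a submersion. Then $f$ is open, and for every $x\in\Omega$ and $\e>0$ there is a neighbourhood of $x$ in which all the level sets of $f$ are $\e$-flat with respect to $\ker Df(x)$.
\end{prop}
\begin{proof}
By \cite[Theorem 1.2]{Mag13}, every $f\in C^1_\G(\Omega,\M)$ satisfies
\begin{equation}\label{strict}
\Delta_{f(x_j),r_j}\circ f\circ\Delta_{x_j,r_j}^{-1}\to Df(x)\quad\text{locally uniformly, if }x_j\to x,\ r_j\to0.
\end{equation}
Hence limits of zeros of these maps lie in $\ker Df(x)$. On a small disc transversal to the kernel at any of its points, the maps converge uniformly to an affine isomorphism. By degree theory the image of the disc eventually contains a neighbourhood of $0$. Both assertions follow.
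\end{proof}

Let $\Theta(\mu)=\sup_{y\in B(0,1)}\mu(B(y,1))$. The \emph{Federer density} of a Radon measure $\mu$ is the Borel function $\theta^\alpha(\mu,x)=\limsup_{r\to0}\Theta(\mu_{x,r})$. We use the following theorem (see \cite{Mag15} and \cite[Section 2.2]{JNV}; it is trivial for $\alpha=0$): if $0<\theta^\alpha(\mu,\cdot)<\infty$ on a Borel set $A$, then
\begin{equation}\label{federer}
\mu\llcorner A=\theta^\alpha(\mu,\cdot)\,\cS^\alpha\llcorner A.
\end{equation}

\begin{rema}\label{theta}
Let $\lambda$ be a Haar measure of a homogeneous subgroup $\K$ of metric dimension $\alpha$. By \eqref{federer}, $\lambda=\Theta(\lambda)\cS^\alpha\llcorner\K$. Hence $\Theta(\cS^\alpha\llcorner\K)=1$ and $2^{-\alpha}\le\cS^\alpha(\K\cap B(0,1))\le1$. Moreover, $\mu_j\to\lambda$ weakly implies $\Theta(\mu_j)\to\Theta(\lambda)$, as one sees by comparing with slightly larger and slightly smaller balls. Thus, if $\mu_{x,r}\to c\,\cS^\alpha\llcorner\K$ as $r\to0$, then $\theta^\alpha(\mu,x)=c$.
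\end{rema}

Fix now a homogeneous subgroup $\K$ of metric dimension $N$ and a graded linear complement $H$ of $\K$ in $\G$. We assume neither that $\K$ is normal nor that $H$ is a subgroup. Implicit constants may depend on $\G$, $d$, $\K$, $H$. Let $z:\G\to\K$ and $u:\G\to H$ be the linear projections. Let $\omega$ be the left invariant form whose value at $0$ is the pull-back by $z$ of a volume form of $\K$, and let $\lambda$ be the Haar measure that it induces on $\K$. The form $\omega$ has \emph{weight} $N$, that is, $\delta_t^*\omega=t^N\omega$, and $i_X\omega=0$ for $X\in H$.

For a linear map $a:\K\to H$ and $X,Y\in\K$ put
$$\Pi_a=\{k+ak:k\in\K\},\qquad E(a)(X,Y)=(u-az)[X+aX,Y+aY].$$
A smooth submanifold $S$ has \emph{slope} $\xi$ at $y$ if its tangent space at $y$, left translated to $0$, is $\Pi_\xi$. Such submanifolds will be oriented and measured by $\omega$. For $X,Y\in\K$ the fields $\tilde X=X+\xi X$ and $\tilde Y=Y+\xi Y$ are tangent to $S$. So is their bracket, which gives
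\begin{equation}\label{frob}
\tilde X(\xi Y)-\tilde Y(\xi X)+E(\xi)(X,Y)=0.
\end{equation}

A \emph{model} is a set $w\Pi_a$, where $w\in\G$ and $a$ is small and \emph{graded}, that is, layer preserving. Charts map models to models with the same $a$. The model is the zero set of $G_{w,a}(y)=(u-az)(w^{-1}y)$, and for bounded $w,y$ the quantity $|G_{w,a}(y)|$ is comparable to the Euclidean distance from $y$ to $w\Pi_a$. Two models are \emph{$O(\eta)$-close} if the defining function of each is $O(\eta)$ on bounded parts of the other. These functions are polynomials of bounded degree, so the same bound then holds for their tangential derivatives. Iterated brackets of bounded elements of $\Pi_a$ lie within $O(|E(a)|)$ of $\Pi_a$. Hence, by the Baker--Campbell--Hausdorff formula, on bounded sets
\begin{equation}\label{bch}
\begin{gathered}
w'\Pi_a\text{ is }O(|E(a)|)\text{-close to }w\Pi_a\text{ if }w'\in w\Pi_a,\\
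\text{and }w\Pi_a\text{ has slope }a+O(|E(a)|).
\end{gathered}
\end{equation}

In the rest of this section $\Sigma$ is $\e$-flat with respect to $\K$, with $\e$ small, and $\tau$ is either $0$ or a power of $2$. We are given a measure $\sigma$ on $\Sigma$, and all the pairs $(x,t)$ under consideration satisfy $x\in\Sigma$, $t\ge\tau$ and
\begin{equation}\label{standing}
\Big|\int\psi\,d\sigma_{x,t}-\int\psi\,d\lambda\Big|\lesssim\sqrt\e\,\|\psi\|_{C^1}\qquad\text{if }\operatorname{spt}\psi\subset B(0,2).
\end{equation}
In particular $\sigma(B(x,t))$ is comparable to $t^N$.

\begin{defi}
Let $c_0>0$ be a small constant, chosen in the next proof. We set
$$\gamma(x,t)=\frac{\e\tau}t+\min\Big\{|E(a)|+\|G_{h,a}\|_{L^2(B(0,1),\sigma_{x,t})}\Big\},$$
where the minimum is over $h\in H$ and graded $a$ with $|h|+|a|\le c_0$. A minimizer gives the \emph{optimal model} for $(x,t)$, which is $h\Pi_a$ in the chart $(x,t)$. We write $\gamma^*(x,t)$ for $\gamma(x,Ct)$, where $C$ is a numerical constant that will be increased finitely many times.
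\end{defi}

\begin{prop}\label{compare}
We have $\gamma\lesssim\e$, and minimizers satisfy $|h|+|a|\lesssim\e$. Suppose that $B(x',t')\subset B(x,t)$, that $t\le\Lambda t'$, and that $\e$ is small in terms of $\Lambda$. Then $\gamma(x',t')\lesssim_\Lambda\gamma(x,t)$, and the two optimal models are $O_\Lambda(\gamma(x,t))$-close in either chart.
\end{prop}
\begin{proof}
The derivative of $(h,a)\mapsto G_{h,a}|_\K$ at the origin is injective. Indeed, the image of $(h,a)$ takes the value $-h$ at $0$, and equals $-a$ if $h=0$. The difference quotients of $(h,a)\mapsto G_{h,a}$ form a bounded set of polynomials. So for small $c_0$ and $\e$, \eqref{standing} gives
\begin{equation}\label{coercive}
\|G_{h,a}-G_{h',a'}\|_{L^2(B(0,1),\sigma_{x,t})}\gtrsim|h-h'|+|a-a'|
\end{equation}
for any two competitors. By flatness, the competitor $(0,0)$ gives $\gamma\lesssim\e$, and then \eqref{coercive} bounds the minimizers.

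In the chart $(x',t')$, the optimal model $w\Pi_a$ for $(x,t)$ is $O_\Lambda(\e)$-close to $\K$. Hence it meets $H$ at a point $h'=O_\Lambda(\e)$. By \eqref{bch} it is $O_\Lambda(|E(a)|)$-close to $h'\Pi_a$. Thus $(h',a)$ is a competitor for $(x',t')$ with value $O_\Lambda(\gamma(x,t))$, and \eqref{coercive} compares it with the minimizer.
\end{proof}

We now glue the models. For each dyadic $r\ge\tau$ choose a maximal $r$-separated subset of $\Sigma$, and let $(x_i,r_i)$ enumerate the resulting pairs. Let $w_i\Pi_{a_i}$ be the optimal model for $(x_i,r_i)$ if $r_i>\tau$, and let $w_i=x_i$, $a_i=0$ if $r_i=\tau$. Choose smooth functions $\chi_i(y,t)\ge0$, supported in $B(x_i,3r_i)\times(r_i/2,2r_i)$, with scale invariant bounds on their derivatives, whose sum is $1$ when $t\ge\tau$ and $d(y,\Sigma)\le t/2$. Put
$$S_t=\Big\{y:\ d(y,\Sigma)<t/2,\quad\sum\nolimits_i\chi_i(y,t)\,G_{w_i,a_i}(y)=0\Big\}.$$

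\begin{prop}\label{surfaces}
Work in the chart $(x,t)$, inside $B(0,10)$, and let $w\Pi_a$ be the optimal model in the definition of $\gamma^*(x,t)$. For $1/2\le s\le2$ with $st\ge\tau$, the set $S_{st}$ has the form
$$\{w(k+ak+\phi(k,s))\},\qquad k\in\K,\quad\phi(k,s)\in H,\quad\|\phi\|_{C^3}\lesssim\gamma^*(x,t).$$
In this chart its slope is $a+O(\gamma^*(x,t))$, and its velocity with respect to $s$, taken in the left translates of $H$, is $O(\gamma^*(x,t))$ in $C^1$.

Let $Z$ be the corresponding velocity of $S_t$ with respect to $t$. If $\alpha$ is a left invariant form with the same degree and weight as $\omega$, then on $S_t\cap B(x,10t)$
\begin{equation}\label{kappa}
i_Z\,d\alpha=t^{-1}\kappa^\alpha\,\omega,\qquad|\kappa^\alpha|\lesssim_\alpha\gamma^*(x,t)^2.
\end{equation}
\end{prop}
\begin{proof}
In the chart, each relevant $w_i$ is within $O(\e)$ of some $k_i\in\K$, and $a_i=O(\e)$. So the defining function is an $O(\e)$ perturbation, with its derivatives, of $G_0(y)=\sum\chi_i\,u(k_i^{-1}y)$. Write $y=kh$ with $k\in\K$ and $h\in H$. The component of $u(k_i^{-1}kh)$ in $V_j$ is that of $h$, plus terms each of which contains a lower component of $h$. By induction on $j$, $|G_0(kh)|$ is comparable to $|h|$. Hence the zeros of the defining function lie within $O(\e)$ of $\K$, and there its transversal derivative is uniformly invertible. Thus $S_{st}$ is a single smooth sheet, $O(\e)$-close to $\K$ in $C^1$.

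By Proposition \ref{compare}, each relevant $G_{w_i,a_i}$ is $O(\gamma^*)$ on $w\Pi_a$, with its tangential derivatives. When $r_i=\tau$ this holds because $\gamma^*\gtrsim\e$. The implicit function theorem gives $\phi$, and \eqref{bch} gives the slope.

By homogeneity $\kappa^\alpha=d\alpha(v\wedge\mathbf t)$, where $v$ is the velocity in the chart and $\mathbf t$ is the tangent multivector there, both left translated to $0$, with $\omega(\mathbf t)=1$. The multivector $\mathbf t_a$ of the graded space $\Pi_a$ has weight $N$. So all the components of $v\wedge\mathbf t_a$ have weight greater than $N$, whereas $d\alpha$ has weight $N$. Therefore $\kappa^\alpha=d\alpha(v\wedge(\mathbf t-\mathbf t_a))$, and both factors are $O(\gamma^*)$.
\end{proof}

\begin{rema}\label{bottom}
If $\tau>0$, the surface $S_\tau$ does not depend on $\sigma$. The first paragraph of the proof shows, without using $\sigma$, that it is $O(\e)$-close to $\K$ in $C^1$ in every chart $(x,\tau)$.
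\end{rema}

\section{Ahlfors regularity and coarea formula}
Both parts of Theorem \ref{main} will be deduced from the next result.

\begin{theo}\label{core}
Assume that $\K$ is stratified. There are $\e_0,M_0>0$ with the following property. If $\e\le\e_0$ and $\Sigma$ is $\e$-flat with respect to $\K$ in $U$, then there is a Radon measure $\sigma$ on $\Sigma\cap U$ such that, whenever $x\in\Sigma$ and $B(x,M_0r)\subset U$,
\begin{equation}\label{A}
\Big|\int\psi\,d\sigma_{x,r}-\int\psi\,d\lambda\Big|\le\sqrt\e\,\|\psi\|_{C^1}\qquad\text{if }\operatorname{spt}\psi\subset B(0,2),
\end{equation}
and the numbers $\gamma$, defined with $\tau=0$, satisfy $\int_{B(x,r)}\int_0^r\gamma^2\,\frac{dt}t\,d\sigma\lesssim\e r^N$.
\end{theo}

\begin{proof}
Fix first a small dyadic $\tau>0$. By Remark \ref{bottom} and flatness, there is a Borel map $\mathsf p:S_\tau\to\Sigma$ with $|\Delta_{\mathsf p(y),\tau}(y)|\lesssim\e$. Let $\sigma=\mathsf p_\#(\omega|_{S_\tau})$. Call $(x,r)$ \emph{admissible} if $x\in\Sigma$, $r\ge\tau$ and $B(x,2Mr)\subset U$, where $M$ is a large numerical constant. We prove that every admissible pair satisfies \eqref{A} and
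\begin{equation}\label{B}
\int_{B(x,r)}\int_\tau^r\gamma(y,t)^2\,\frac{dt}t\,d\sigma(y)\le\e r^N.
\end{equation}

For $r\le2\tau$ the two estimates hold with $O(\e)$ and $O(\e^2)$ in place of $\sqrt\e$ and $\e$. So let $r>2\tau$, and assume them for all admissible pairs of radius at most $r/2$. We pass to the chart $(x,r)$ and rescale $\tau$, so that $x=0$ and $r=1$. We take $M$ so large that all the balls used below lie in $B(0,M/4)$.

The pairs centered in $\Sigma\cap B(0,M)$ with radius in $[\tau,1/2]$ are admissible. For the larger radii that we use, \eqref{A} holds up to a constant factor. To see this, split $\psi$ into pieces supported in unit balls, and observe that nearby cosets $x'\K$, $x'\in\Sigma$, are $O(\e)$-close to each other. Also \eqref{B} holds for these radii up to a constant factor, by covering and because $\gamma\lesssim\e$. In particular the results of Section 2 apply. We must recover the exact constants for the pair $(0,1)$.

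Let $K=\K\cap V_1$. Let $\mathcal A$ consist of $\omega$ and of the forms $\ell\wedge i_X\omega$. Here $X$ runs through a basis of $K$, and $\ell$ through a basis of the linear functionals on $\G$ vanishing on $K\oplus V_2\oplus\dots\oplus V_\iota$. These forms have weight $N$, and on a submanifold of slope $\xi$
\begin{equation}\label{slopeform}
\ell\wedge i_X\omega=\ell(\xi X)\,\omega.
\end{equation}
For $\alpha\in\mathcal A$ write $\mathsf p_\#(\alpha|_{S_\tau})=\varphi^\alpha\sigma$. Then $\varphi^\omega=1$, and $|\varphi^\alpha|\lesssim\e$ for the other forms.

\medskip
\textbf{Claim 1.} For $\alpha\in\mathcal A$ there are functions $F^\alpha_s=\varphi^\alpha+\int_\tau^sg^\alpha_t\,\frac{dt}t$, $\tau\le s\le1$, on $\Sigma\cap B(0,20)$, such that
\begin{equation}\label{g}
|g_t^\alpha(x)|+t\operatorname{Lip}\big(g^\alpha_t|_{B(x,3t)}\big)\lesssim\gamma^*(x,t)^2
\end{equation}
and, if $\operatorname{spt}\psi\subset B(0,3)$,
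\begin{equation}\label{variation}
\Big|\int_{S_s}\psi\,\alpha-\int\psi F_s^\alpha\,d\sigma\Big|\lesssim\|\psi\|_{C^1}\Big(\e\tau+\int_\tau^s\!\int_{B(0,10)}\gamma^*(y,t)\,d\sigma(y)\,dt\Big).
\end{equation}
The same holds in every chart $(x,r)$ with $x\in\Sigma\cap B(0,1)$ and $\tau\le r\le1$.

\smallskip
For $s=\tau$ the estimate follows from the choice of $\mathsf p$. By the formulas of Cartan and Stokes,
$$\frac d{dt}\int_{S_t}\psi\,\alpha=\int_{S_t}i_Z(d\psi\wedge\alpha)+\frac1t\int_{S_t}\psi\,\kappa^\alpha\omega.$$
In a chart of scale $t$, the form $d\psi$ has size $O(t\|\psi\|_{C^1})$ and $tZ$ has size $O(\gamma^*)$. So the first integrand is $O(\|\psi\|_{C^1}\gamma^*)\,\omega$. The measures $\omega|_{S_t}$ and $\sigma$ both give mass comparable to $t^N$ to the balls of radius $t$ centered on $\Sigma$. By Proposition \ref{compare}, this term is therefore accounted for in \eqref{variation}.

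For the second term take a smooth $\chi\ge0$, equal to $1$ on $B(0,2)$ and supported in $B(0,3)$, and set
$$g^\alpha_t(x)=\int_{y\in S_t}\frac{\chi(\Delta_{y,t}(x))}{\int\chi\circ\Delta_{y,t}\,d\sigma}\,\kappa^\alpha(y,t)\,\omega.$$
Then \eqref{g} follows from \eqref{kappa}. Replacing $\int_{S_t}\psi\kappa^\alpha\omega$ by $\int\psi g_t^\alpha d\sigma$ amounts to replacing $\psi(y)$ by an average of $\psi$ on $B(y,3t)$. This changes $\psi(y)$ by $O(t\|\psi\|_{C^1})$. Integration in $t$ gives \eqref{variation}. The construction commutes with the charts, so the claim is proved.

\medskip
\textbf{Claim 2.} The pair $(0,1)$ satisfies \eqref{A}.

\smallskip
Use \eqref{variation} with $\alpha=\omega$ and $s=1$. The right side is $O(\e\|\psi\|_{C^1})$. By \eqref{g} and the inductive hypothesis, $\int_{B(0,2)}|F_1^\omega-1|\,d\sigma\lesssim\e$. Finally, $S_1$ is $O(\e)$-close to $\K$ in $C^1$. So \eqref{A} holds with $O(\e)$ in place of $\sqrt\e$.

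\medskip
Let $R$ be a large numerical constant. For $x\in\Sigma\cap B(0,1)$ and $\tau\le r\le1$ define
\begin{align*}
\Gamma(x,r)^2&=r^{-N-1}\int_\tau^{Rr}\!\int_{B(x,Rr)}\gamma(y,t)^2\,d\sigma(y)\,dt,\\
\osc(x,r)&=\max_{\alpha\in\mathcal A}\ \sup_\psi\ r^{-N}\Big|\int\psi F_r^\alpha\,d\sigma\Big|.
\end{align*}
The supremum is over the $r^{-1}$-Lipschitz functions on $(\G,d)$ that are supported in $B(x,3r)$ and satisfy $\int\psi\,d\sigma=0$. The stratification of $\K$ is used only in the next claim.

\medskip
\textbf{Claim 3.} For every $\eta>0$ there is $C_\eta$ such that, if $\e$ is small in terms of $\eta$,
$$\gamma(x,r)\le\eta\,\Gamma(x,r)+C_\eta\big(\osc(x,r)+\e\tau/r\big).$$

Suppose not. After passing to the charts $(x,r)$, we find a sequence of configurations with $\e_j\to0$ such that, at the pair $(0,1)$,
$$\gamma_j>\eta\,\Gamma_j+j(\osc_j+\e_j\tau_j).$$
By Proposition \ref{compare}, $\gamma_j\lesssim\gamma_j(0,10)\lesssim\Gamma_j\lesssim\e_j$. Hence $\tau_j\to0$ and $\osc_j+\e_j\tau_j=o(\Gamma_j)$. Also $\sigma_j\to\lambda$ on the balls we use, by \eqref{standing}. We shall obtain the contradiction $\gamma_j=o(\Gamma_j)$.

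Let $w_j\Pi_{a_j}$ be the optimal model for $(0,10)$. Then $w_j\to0$ and $a_j\to0$, and we translate everything by $w_j^{-1}$. Along a subsequence, $E(a_j)/\Gamma_j$ converges to a bilinear map $e$, which respects the grading.

Fix a small dyadic $s$. For large $j$, Propositions \ref{compare} and \ref{surfaces} show that, over $\K\cap B(0,3)$,
$$S_{j,s}=\{k+a_jk+\Gamma_jv_{j,s}(k)\},\qquad\|v_{j,s}\|_{C^3}\le C_s.$$
By a diagonal argument we may assume that $v_{j,s}\to v_s$ in $C^2$ for each such $s$. Proposition \ref{compare} also gives
\begin{equation}\label{onescale}
\int_{B(0,10)}\gamma_j^*(y,s)^2\,d\sigma_j(y)\lesssim\Gamma_j^2/s.
\end{equation}
In a chart $(y,s)$, the Euclidean distance to $S_{j,s}$ has $L^2$ norm $O(\gamma_j^*(y,s))$ on the unit ball. Undoing the chart multiplies Euclidean distances by $O(s)$. So the functions $v_j=(u-a_jz)/\Gamma_j$ satisfy, for large $j$,
\begin{equation}\label{approx}
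\|v_j-v_{j,s}\circ z\|_{L^2(B(0,2),\sigma_j)}\lesssim\sqrt s.
\end{equation}
It follows that $v_s$ converges in $L^2(\mathcal O,\lambda)$ to some $v$ as $s\to0$, where $\mathcal O=\{k\in\K:d(0,k)<2\}$. This set is connected, being star-shaped under dilations.

Next we consider the slopes. The slope of a graph $\{k+\phi(k)\}$ is a smooth function of $(k,\phi,d\phi)$. Let $\mathcal D$ be its linearization at $\phi=0$. This is a first order linear operator in which the coefficient of $d\phi$ is invertible. Write the slope of $S_{j,s}$ as $a_j+\Gamma_j\vartheta_{j,s}$, and that of $\Pi_{a_j}$ as $a_j+\Gamma_j\vartheta_j^0$. By \eqref{bch} we may assume that $\vartheta_j^0\to\vartheta^0$ smoothly. Then $\vartheta_{j,s}\to\vartheta_s=\mathcal Dv_s+\vartheta^0$ in $C^1$. As $s\to0$,
$$\vartheta_s\to\vartheta=\mathcal Dv+\vartheta^0\qquad\text{as distributions on }\mathcal O.$$

We show that, for $X\in K$, $\vartheta X$ is a constant vector of $V_1$. In a chart of scale $s$, the slope of $S_{j,s}$ is graded up to $O(\gamma_j^*)$. Hence the components of $\Gamma_j\vartheta_{j,s}X$ in the higher layers are $O(s\gamma_j^*)$. By \eqref{onescale} those of $\vartheta_sX$ are $O(\sqrt s)$ in $L^2$, and so those of $\vartheta X$ vanish.

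For the first layer, take a smooth $\psi$ supported in the interior of $B(0,2)$, with $\int\psi\,d\lambda=0$. Subtracting small multiples of a fixed bump function, we get $\psi_j\to\psi$ smoothly with $\int\psi_j\,d\sigma_j=0$. For every $\alpha\in\mathcal A$ we have $\int\psi_jF^\alpha_1d\sigma_j=o(\Gamma_j)$, by the bound on $\osc_j$. By \eqref{g}, $F^\alpha_1-F^\alpha_s$ is $O(\Gamma_j^2/s)=o(\Gamma_j)$ in $L^1(B(0,2),\sigma_j)$. By the Cauchy--Schwarz inequality, the right side of \eqref{variation} is $O_\psi(\sqrt s\,\Gamma_j)+o(\Gamma_j)$. Hence
$$\limsup_{j\to\infty}\ \Gamma_j^{-1}\Big|\int_{S_{j,s}}\psi_j\,\alpha\Big|\lesssim_\psi\sqrt s\qquad\text{for all }\alpha\in\mathcal A.$$
By \eqref{slopeform}, $\ell\wedge i_X\omega-\ell(a_jX)\,\omega=\Gamma_j\,\ell(\vartheta_{j,s}X)\,\omega$ on $S_{j,s}$. Therefore $|\int\psi\,\ell(\vartheta_sX)\,d\lambda|\lesssim_\psi\sqrt s$. So $\ell(\vartheta X)$ annihilates all test functions of mean zero, and it is constant.

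Now divide \eqref{frob} for $S_{j,s}$ by $\Gamma_j$, and let $j\to\infty$ and then $s\to0$. For all $X,Y\in\K$ we obtain
\begin{equation}\label{linfrob}
X(\vartheta Y)-Y(\vartheta X)+e(X,Y)+u\big([\vartheta X,Y]+[X,\vartheta Y]\big)-\vartheta[X,Y]=0.
\end{equation}
Suppose that $X\in K$, $Y\in\K\cap V_i$ and that $\vartheta Y$ is a constant vector of $V_i$. Then \eqref{linfrob} shows that $\vartheta[X,Y]$ is a constant vector of $V_{i+1}$. Since $\K$ is stratified, $\vartheta$ is a constant graded map $b$. Equation \eqref{linfrob} now reads $e+E'(0)b=0$. Thus the graded maps $a_j'=a_j+\Gamma_jb$ satisfy
$$E(a_j')=o(\Gamma_j).$$
By \eqref{bch}, $\Pi_{a_j'}$ has slope $a_j'+o(\Gamma_j)$. Regarding $b$ also as a function on $\K$, this means that $\mathcal Db+\vartheta^0=b$. Hence $\mathcal D(v-b)=0$.

The left translates of $\K$ have slope $0$. So for each $h\in H$ the function $\mathsf T(k)h=u\big(\frac d{ds}\big|_{s=0}(sh)k\big)$ is in the kernel of $\mathcal D$. The linear maps $\mathsf T(k):H\to H$ are unipotent, and therefore the equation $\mathcal D\phi=0$ is equivalent to $d(\mathsf T^{-1}\phi)=0$. We conclude that $v(k)=bk+\mathsf T(k)h$ for some $h\in H$.

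The model $(\Gamma_jh)\Pi_{a_j'}$ is then the graph of $a_j+\Gamma_jv+o(\Gamma_j)$. By \eqref{approx}, letting $j\to\infty$ and then $s\to0$, the distance to this model is $o(\Gamma_j)$ in $L^2(B(0,3/2),\sigma_j)$. Translate back by $w_j$, and move the base point into $H$ as in Proposition \ref{compare}, at the cost of $O(|E(a_j')|)$. The resulting competitor shows that $\gamma_j=o(\Gamma_j)$. This proves the claim.

\medskip
\textbf{Claim 4.} The pair $(0,1)$ satisfies \eqref{B}.

\smallskip
Let $\|\cdot\|$ denote the $L^2$ norm on $B(0,1)\times[\tau,1]$ for the measure $d\sigma\,dr/r$. Clearly $\|\e\tau/r\|\lesssim\e$. By Fubini's theorem and the inductive hypothesis,
$$\|\Gamma\|^2\lesssim\int_{B(0,R+1)}\int_\tau^R\gamma^2\,\frac{dt}t\,d\sigma\lesssim\e.$$
We now prove that $\|\osc\|\lesssim\e$. Define $\osc_1$ in the same way as $\osc$, with $F^\alpha_1$ in place of $F_r^\alpha$. The test functions have mean zero, so \eqref{g} gives
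$$\osc(x,r)\le\osc_1(x,r)+C\int_r^1\frac rt\,\gamma^*(x,t)^2\,\frac{dt}t.$$
By Young's inequality the last term has norm $\lesssim\|(\gamma^*)^2\|\lesssim\e$.

For $r_i/2<r\le r_i$ and $x\in B(x_i,r_i)$, the test functions for $(x,r)$ are $2/r_i$-Lipschitz, have mean zero, and are supported in $B(x_i,4r_i)$. Fix $\alpha$, and let $\psi_i$ be a function of this class that maximizes $|\int\psi_iF_1^\alpha d\sigma|$. The Gram matrix of the functions $r_i^{-N/2}\psi_i$ in $L^2(\sigma)$ has entries $O((r_{i'}/r_i)^{1+N/2})$ for $r_{i'}\le r_i$, and these vanish unless the supports meet. By Schur's test with the weights $r_i^{N/2}$, the matrix is bounded on $\ell^2$. Hence, for every constant $c$,
$$\sum_ir_i^{-N}\Big|\int\psi_iF_1^\alpha\,d\sigma\Big|^2\lesssim\int_{B(0,20)}|F_1^\alpha-c|^2\,d\sigma.$$
Choose $c=1$ for $\alpha=\omega$ and $c=0$ otherwise. With $I_t(x)=\int_\tau^t\gamma^*(x,s)^2\frac{ds}s$, we obtain $\|\osc_1\|^2\lesssim\e^2+\int_{B(0,20)}I_1^2\,d\sigma$. By Proposition \ref{compare} we may bound $\gamma^*(x,t)^2$ by its average on $B(x,t)$, after increasing the constant in $\gamma^*$. Using the inductive hypothesis twice, we find
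\begin{align*}
\int_{B(0,20)}I_1^2\,d\sigma&=2\int_{B(0,20)}\int_\tau^1\gamma^*(x,t)^2I_t(x)\,\frac{dt}t\,d\sigma(x)\\
&\lesssim\int_{B(0,21)}\int_\tau^1\gamma^*(y,t)^2\Big(t^{-N}\!\int_{B(y,t)}I_t\,d\sigma\Big)\frac{dt}t\,d\sigma(y)\lesssim\e^2.
\end{align*}
So $\|\osc\|\lesssim\e$, and Claim 3 yields $\|\gamma\|^2\le C\eta^2\e+CC_\eta^2\e^2$, with $C$ independent of $\eta$. Choosing first $\eta$ and then $\e_0$ small proves the claim.

\medskip
The induction is complete. Denote by $\sigma^\tau$, $\gamma^\tau$ the objects just constructed. By \eqref{A}, $\sigma^\tau$ converges weakly in $U$ to some $\sigma$ along a sequence $\tau\to0$, and \eqref{A} passes to the limit. Taking limits of optimal models and using Proposition \ref{compare}, we get
$$\gamma(y,t)^2\lesssim\liminf_{\tau\to0}\gamma^\tau(y,2t)^2\lesssim\liminf_{\tau\to0}\ t^{-N}\int_{B(y,t)}\gamma^\tau(y',3t)^2\,d\sigma^\tau(y').$$
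The Carleson estimate for $\sigma$ follows from \eqref{B} by Fatou's lemma and Fubini's theorem, with $M_0$ a fixed multiple of $M$.
\end{proof}

\begin{coro}\label{blowup}
Let $\K$ be stratified, and let $x_j\in\Sigma_j$, $x_j\to x$, $r_j\to0$. Assume that for every $\e>0$ there is a neighbourhood of $x$ in which all the sets $\Sigma_j$ are $\e$-flat with respect to $\K$. Then $(\cS^N\llcorner\Sigma_j)_{x_j,r_j}\to\cS^N\llcorner\K$ weakly.
\end{coro}
\begin{proof}
Fix $\e$, and let $\sigma_j$ be given by Theorem \ref{core}. By \eqref{A} and Remark \ref{theta}, at every point of $\Sigma_j$ near $x$ the Federer density of $\sigma_j$ is $\Theta(\lambda)+o(1)$, where the error tends to $0$ with $\e$, uniformly. By \eqref{federer}, $\sigma_j=(\Theta(\lambda)+o(1))\,\cS^N\llcorner\Sigma_j$ there. Apply \eqref{A} at the pairs $(x_j,\Lambda r_j)$, with $\Lambda$ so large that the given test function is supported in $B(0,\Lambda)$. Then let $j\to\infty$ and $\e\to0$.
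\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Part (i) follows from Corollary \ref{blowup} and Remark \ref{theta}. We prove (ii).

For a Lipschitz map, the upper integral of $\cS^{N-P}(A\cap f^{-1}(m))$ is at most a constant times $\cS^N(A)$ \cite[2.10.25]{Fed}. So we may discard $\cS^N$-null sets. Next, let $A$ be a compact set on which $Df(x)|_{\T_x}$ is not surjective. By (i), $A$ is covered by $O(r^{-N})$ balls $B_i$ of radius $r$ centered on $A$. By \eqref{strict}, $\cS^P(f(\Sigma\cap B_i))=o(r^P)$ uniformly. Hence the integral of $\sum_ir^{N-P}\mathbf 1_{f(\Sigma\cap B_i)}$ tends to $0$, and by Fatou's lemma both sides of the formula vanish for $A$. It remains to work near a point $x_0$ where $Df(x_0)|_{\T_{x_0}}$ is surjective.

Let $\hat\Sigma\subset\G\times\M$ be the graph of $f|_\Sigma$, and let $\pi$, $L$ be the projections onto $\G$, $\M$. By \eqref{strict}, $\hat\Sigma$ is a regular submanifold. Its tangent groups $\hat\T_x$ are the graphs of $Df$ over the tangent groups of $\Sigma$, so they are stratified. Let $\K$ be the one at $(x_0,f(x_0))$. As $L(\K)=\M$, we can choose $H\subset\ker L$. Then $\omega=\omega'\wedge L^*\mathrm{vol}$, where $\mathrm{vol}$ is the left invariant form inducing $\cS^P$ and $\omega'$ is left invariant of weight $N-P$.

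Apply Theorem \ref{core} to $\hat\Sigma$, and build the surfaces $S_t$ with $\tau=0$. We work in a small neighbourhood of $(x_0,f(x_0))$, with $0<t\le t_0$ and $t_0$ small. Each $\hat\T_x$ is a model $\Pi_a$ with $E(a)=0$. Therefore $\gamma(x,t)\to0$ uniformly as $t\to0$. By \eqref{coercive} and Proposition \ref{surfaces},
\begin{equation}\label{C1}
\Delta_{x,t}S_t\to\hat\T_x\qquad\text{locally in }C^1.
\end{equation}

Between the times $t$ and $t/2$, a trajectory of $Z$ moves a distance $O(\e^{1/\iota}t)$, where $\iota$ is now the step of $\G\times\M$. This distance is also $o(t)$, uniformly. Following the trajectories down to time $0$ thus defines continuous maps $\Phi_t:S_t\to\hat\Sigma$ with $d(\Phi_t(y),y)=o(t)$. Every point of $\hat\Sigma$ is a limit of points of $S_s$ as $s\to0$. Flowing these up to time $t$ and using compactness, we see that the image of $\Phi_t$ covers our neighbourhood in $\hat\Sigma$.

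The maps $\Phi_t$ are also injective. Suppose that two trajectories end at $x$, and let $D(t)$ be their Euclidean distance at time $t$ in the chart $(x,t)$. This function is bounded. In the chart the velocity is $O(\e)$-Lipschitz, and $\delta_2$ at least doubles Euclidean distances. So $D(t/2)\ge\frac32D(t)$, which forces $D=0$. We may therefore write $x_t=\Phi_t^{-1}(x)$, and $x_t$ is continuous in $x$.

Put $\mu^t=(\Phi_t)_\#(\omega|_{S_t})$ and $\mu^t_m=(\Phi_t)_\#(\omega'|_{S_t\cap L^{-1}(m)})$. Write $\mu=\mu^{t_0}$ and $\mu_m=\mu_m^{t_0}$. By Fubini's theorem,
\begin{equation}\label{fubini}
\mu=\int_\M\mu_m\,d\cS^P(m).
\end{equation}
Since $Z$ takes values in $H$, the flow preserves $L$, and $i_Z\omega=0$. By Cartan's formula and \eqref{kappa},
$$\mu^t=J_t\,\mu,\qquad\mu^t_m=J_t\,\mu_m,\qquad J_t(x)=\exp\Big(-\int_t^{t_0}\kappa^\omega(x_s,s)\,\frac{ds}s\Big).$$
The factor is the same in both identities because $L^*\mathrm{vol}$ is preserved.

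Let $\mathcal G$ be the set of $x\in\hat\Sigma$ with $\int_0^{t_0}\gamma^*(x,s)^2\frac{ds}s<\infty$. It has full $\cS^N$-measure by Theorem \ref{core}. For $x\in\mathcal G$, $J_t(x)$ has a limit $J(x)\in(0,\infty)$. In fact, for each $\Lambda>1$, $J_r\to J(x)$ uniformly on $\hat\Sigma\cap B(x,\Lambda r)$ as $r\to0$. Indeed, let $x'$ lie in this ball. The times $r\le s\le\Lambda r$ contribute $o(1)$ to $\log J_r(x')$. For $s\ge\Lambda r$ we have $|\kappa^\omega(x'_s,s)|\lesssim\gamma^*(x,s)^2$, while $x_s'\to x_s$ for each fixed $s$. So dominated convergence applies. Together with \eqref{C1}, this gives, for $x\in\mathcal G$ and $m=L(x)$,
$$\mu_{x,r}\to J(x)^{-1}\,\omega|_{\hat\T_x},\qquad(\mu_m)_{x,r}\to J(x)^{-1}\,\omega'|_{\hat\T_x\cap\ker L}.$$

We now identify $\hat\Sigma$ with $\Sigma$ through $\pi$, which is locally bi-Lipschitz on $\hat\Sigma$ and commutes with the charts. The measures $\omega|_{\hat\T_x}$ and $\omega'|_{\hat\T_x\cap\ker L}$ project to Haar measures
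$$c(x)\,\cS^N\llcorner\T_x\qquad\text{and}\qquad c'(x)\,\cS^{N-P}\llcorner(\T_x\cap\ker Df(x)).$$
By Remark \ref{theta}, $c$ and $c'$ are continuous. Fubini's theorem on $\hat\T_x$ gives $c(x)=c'(x)\,C_P(Df(x)|_{\T_x})$. By Remark \ref{theta} and \eqref{federer}, on $\mathcal G$ we have
$$\mu=\frac cJ\,\cS^N,\qquad\mu_m=\frac{c'}J\,\cS^{N-P}\llcorner f^{-1}(m).$$
Integrating $\mathbf 1_{A\cap\mathcal G}\,J/c'$ in \eqref{fubini} concludes the proof.
\end{proof}

\section{Applications}
\begin{proof}[Proof of Theorem \ref{every}]
Let $\nu_m=\cS^{Q-P}\llcorner f^{-1}(m)$. By Proposition \ref{levelflat} and Corollary \ref{blowup},
\begin{equation}\label{uniform}
(\nu_{f(x_j)})_{x_j,r_j}\to\cS^{Q-P}\llcorner\ker Df(x)\qquad\text{whenever }x_j\to x\text{ in }\Omega,\ r_j\to0.
\end{equation}
By Remark \ref{theta} and compactness, this gives the uniform Ahlfors regularity.

We claim that $m\mapsto\nu_m$ is weakly continuous. Let $m_j\to m$. The measures $\nu_{m_j}$ are locally uniformly bounded, and any subsequential limit $\nu$ is carried by $f^{-1}(m)$. As $f$ is open, each $x\in f^{-1}(m)$ is a limit of points $x_j\in f^{-1}(m_j)$. A diagonal argument and \eqref{uniform} show that $\nu_{x,r}\to\cS^{Q-P}\llcorner\ker Df(x)$ as $r\to0$. So $\nu$ has Federer density $1$ on $f^{-1}(m)$, and $\nu=\nu_m$ by \eqref{federer}.

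By Theorem \ref{main}(ii) with $\Sigma=\Omega$, the quotient in \eqref{level} is the average over $B(m,\rho)$ of the continuous function $m'\mapsto\int\psi\,d\nu_{m'}$. This proves \eqref{level}. Letting $\psi$ decrease to $\mathbf 1_A$ gives \eqref{reverse}.
\end{proof}

When the kernel is not stratified, one can still localize the formula to a thin set of levels.

\begin{coro}\label{planes}
Let $f\in C^1_\G(\Omega,\R^p)$ be a submersion and let $W\subset\R^p$ be an affine plane of dimension $k\ge1$, with direction $W_0$. Assume that $\T_x=Df(x)^{-1}(W_0)$ is stratified for every $x\in f^{-1}(W)$. Then, for every Borel set $A\subset f^{-1}(W)$,
$$\int_AC_k(Df(x)|_{\T_x})\,d\cS^{Q-p+k}(x)=\int_W\cS^{Q-p}(A\cap f^{-1}(m))\,d\cS^k(m).$$
\end{coro}
\begin{proof}
The set $f^{-1}(W)$ is a level set of the composition of $f$ with the projection onto $\R^p/W_0$. By Proposition \ref{levelflat} it is a regular submanifold with tangent groups $\T_x$. Apply Theorem \ref{main}(ii) to the composition of $f$ with a projection onto $W_0$.
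\end{proof}

For $f:\H^n\to\R^{2n}$ and $k=2$, the hypothesis only asks that the horizontal plane $V_1\cap Df(x)^{-1}(W_0)$ be non-isotropic.

We turn to the necessity of our assumptions.

\begin{prop}\label{counter}
Let $L:\G\to\R^p$ be a surjective h-homomorphism and let $K=V_1\cap\ker L$. Suppose that there are $X,Y\in V_1$ and a linear functional $\zeta$ on $V_2$ such that $\zeta([X,Y])=1$, while $\zeta$ vanishes on $[K,K]$, $[X,K]$ and $[Y,K]$. Then there is $f\in C^1_\G(\G,\R^p)$, with $f(0)=0$ and $Df=L$ on $f^{-1}(0)$ near $0$, such that for every small ball $B$ centered at $0$
\begin{equation}\label{tube}
\liminf_{\rho\to0}\frac{\cS^Q(B\cap\{|f|\le\rho\})}{\rho^p}=0,\qquad\limsup_{\rho\to0}\frac{\cS^Q(B\cap\{|f|\le\rho\})}{\rho^p}=\infty.
\end{equation}
Consequently $f^{-1}(0)$ is $\cS^{Q-p}$-null near $0$, and in no neighbourhood of $0$ are almost all level sets uniformly lower Ahlfors regular.
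\end{prop}
\begin{proof}
Property \eqref{tube} is preserved under precomposition with a surjective h-homomorphism. To construct $f$ we may therefore divide by the ideal $\ker\zeta\oplus V_3\oplus\dots\oplus V_\iota$. Then $\G=V_1\times\R$, $[X,Y]=1$, and $K$ commutes with $K$, $X$ and $Y$.

Let $r_k=4^{-k}$ and $\beta_k=\beta_0/\sqrt{k+1}$, with $\beta_0$ small. Put $\ell_0=1$ and, for $k\ge1$,
$$\ell_k=\ell_{k-1}(1-\varsigma_k\beta_k^2/2),\qquad n_k=\ell_{k-1}r_k^{-2}.$$
Since $\sum\beta_k^2=\infty$, we can choose the signs $\varsigma_k=\pm1$ so that $\liminf\ell_k=0$ and $\limsup\ell_k=\infty$. Define curves $q_k=(w_k,t_k):\R\to\G$ by $q_0(s)=(0,s)$ and $q_k=q_{k-1}\cdot(h_k,c_k)$, where
$$h_k(s)=\beta_kr_k\big(\cos(n_ks)X+\varsigma_k\sin(n_ks)Y\big)$$
and $c_k$ is the primitive without constant term of the trigonometric sum $-[\dot w_{k-1},h_k]$. The group law and induction give
$$\dot t_k-\tfrac12[w_k,\dot w_k]=\ell_{k-1}+\dot c_k+[\dot w_{k-1},h_k]-\tfrac12[h_k,\dot h_k]=\ell_k.$$
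We have $15\le n_{k+1}/n_k\le17$, so $\beta_kr_kn_k$ grows geometrically. Hence $|\dot w_k|\lesssim\beta_kr_kn_k$ and $|c_k|\lesssim\beta_k^2r_k^2$. Thus $q_k$ converges to a curve $q$, with $d(q,q_k)\lesssim\beta_kr_k$. Integrating the last display we obtain, for $v,v'\in K$,
\begin{equation}\label{increment}
(q(s)v)^{-1}q(s')v'=\big(v'-v,\ \ell_k(s'-s)\big)\cdot e,\qquad d(0,e)\lesssim\beta_kr_k.
\end{equation}
This holds for $|s-s'|\lesssim1/n_k$ if $k\ge1$, and for all $s,s'$ if $k=0$.

Let $S$ be the closed set $\{q(s)v:s\in\R,\ v\in K\}$, translated so that $q(0)=0$. Take $y=q(s)v$ and $y'=q(s')v'$ with $s\ne s'$, and use \eqref{increment} with the least $k\ge0$ such that $|s-s'|>1/n_{k+1}$. We get $d(y,y')\gtrsim r_k$ and $|L(y^{-1}y')|\lesssim\beta_kr_k$. If $s=s'$, then $L(y^{-1}y')=0$. So $L(y^{-1}y')=o(d(y,y'))$ uniformly on $S$. This is the hypothesis of the Whitney extension theorem \cite{FSSC}, which provides $f\in C^1_\G(\G,\R^p)$ with $f=0$ and $Df=L$ on $S$.

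Let $y\in S$ and $r\le1$. By \eqref{increment}, with $r_k$ comparable to $r$, the set $y\ker L\cap B(y,r)$ lies within $O(\beta_0r)$ of $S$. So if $y$ is a point of $S$ nearest to $x$, then $d(x,S)\lesssim|L(y^{-1}x)|+\beta_0\,d(x,S)$. By \eqref{strict}, $|f(x)|$ is therefore comparable to $d(x,S)$ near $0$.

Consider the points $q(s)v$ with $s\in n_k^{-1}\mathbb Z$ and $v$ in a lattice of mesh $r_k$ in $K$. By the preceding estimates, their mutual distances are $\gtrsim r_k$, and they are $O(r_k)$-dense in $S$. Since $Q=\dim K+p+2$, for large $k$ the measure of $B\cap\{|f|\le r_k\}$ is comparable to $n_kr_k^{Q-\dim K}$, hence to $\ell_kr_k^p$. This proves \eqref{tube}.

We return to the original group. Near $0$, the first limit in \eqref{tube} shows that $f^{-1}(0)$ can be covered by $o(\rho^{p-Q})$ balls of radius $\rho$, along a sequence $\rho\to0$. So it is $\cS^{Q-p}$-null there. Finally, $f$ is open near $0$. Uniform lower regularity of almost all level sets would thus give $\cS^{Q-p}(B\cap f^{-1}(m))\gtrsim1$ for almost every small $m$. By Theorem \ref{main}(ii), this contradicts the same limit.
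\end{proof}

\begin{proof}[Proof of Theorem \ref{heis}]
The space $K=V_1\cap\ker L$ has dimension $2n-p$. If $\ker L$ is not abelian, then $[K,K]=V_2$. This condition is open, so Theorem \ref{every} applies near $0$. Otherwise $K$ is isotropic, and $p\ge n$. If $p=n$, a Lagrangian complement of $K$ is a subgroup complementary to $\ker Df(x)$ for all $x$ near $0$. In this situation the uniform lower regularity is proved in \cite[Section 4]{Corni}. If $p>n$, the symplectic orthogonal of $K$ has dimension $p>n$. It therefore contains two vectors $X,Y$ with $[X,Y]\ne0$, and Proposition \ref{counter} applies.
\end{proof}

\begin{rema}\label{steptwo}
Let $\K=K\oplus K_2$ be any graded group with two layers and $[K,K]\ne K_2$. Choose a basis $T_1,\dots,T_l$ of a complement of $[K,K]$ in $K_2$. Adjoin to $\K$ horizontal vectors $X_i,Y_i$ whose only non-zero brackets are $[X_i,Y_i]=T_i$. We obtain a Carnot group of step two, and its quotient map onto $\R^{2l}$ has kernel $\K$ and satisfies the hypotheses of Proposition \ref{counter}. Hence, among the non-trivial groups with at most two layers, Theorem \ref{main}(i) holds for all regular submanifolds with tangent groups isomorphic to $\K$ if and only if $\K$ is stratified. We do not know a classification of the differentials, as in Theorem \ref{heis}, for an arbitrary pair of Carnot groups.
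\end{rema}

\end{document}
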